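\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}[remark]{Notation}

\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Smooth hypersurfaces with large families of linear spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the scheme $F_k(X)$ of $k$-planes on an arbitrary smooth complex
hypersurface $X\subset\PP^n$ of degree $d$. For $d>n-2k+1$ we determine the
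largest possible dimension of $F_k(X)$. This proves the conjecture of Beheshti
and Starr for all $k$. We also show that $F_k(X)$ has the expected dimension when
$n\ge\binom{d+k-1}{k}+\binom{d+k-2}{k-1}-1$, and that it is integral when this
inequality is strict ($d\ge3$, $k\ge2$). For fixed $k$ and large $d$ this
asymptotically halves the bound of Beheshti and Riedl, and it is asymptotically
optimal. Both results come from one inequality, which compares the degrees of the
comitants defining the $k$-planes with the degree of a system of minors freed of
their common factor.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $V=\C^{n+1}$, let $f$ be a form of degree $d\ge2$ on $V$, and let
\begin{equation}\label{X}
X=\{f=0\}\subset\PP^n=\PP(V).
\end{equation}
Throughout the article $X$ is smooth, that is, the partial derivatives of $f$
have no common zero except the origin. We never assume that $f$ is general.

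\begin{definition}
The \emph{Fano scheme} $F_k(X)$ is the subscheme of the Grassmannian which
parametrizes the $k$-planes contained in $X$. Its \emph{expected dimension} is
$(k+1)(n-k)-\binom{d+k}{k}$.
\end{definition}

Locally $F_k(X)$ is given by $\binom{d+k}{k}$ equations, so the dimension of each
component is at least the expected one. It is classical that $F_k(X)$ is empty
for $2k\ge n$. We shall also use the following existence result.

\begin{proposition}[\cite{DM}]\label{pr:DM}
If $d\ge3$ and $(k+1)(n-k)\ge\binom{d+k}{k}$, then every hypersurface of degree
$d$ in $\PP^n$ contains a $k$-plane.
\end{proposition}

A special smooth hypersurface may carry many more $k$-planes than expected. For
lines, Debarre and de Jong conjectured that this does not happen when $d\le n$.
This was proved for small $d$ (see \cite{B06,LT}), for $n\ge2d-4$ by Beheshti and
Riedl \cite{BR}, and recently in full by Yu \cite{Yu}. Yu shows that an
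irreducible family of lines sweeping out a variety of dimension $y$ has dimension
at most $\max\{2y-d-1,\,n-3\}$.

For $k\ge2$ two ranges have been studied. In the range $d>n-2k+1$, Beheshti and
Starr conjectured that the largest families are those which come from linear
spaces of the largest possible dimension (see \cite{B05} and \cite[\S1]{BR}). The
case $k=1$ is in \cite{Yu}, and planes of large dimension are treated in
\cite{B05,Starr}.

In the opposite range, Harris, Mazur and Pandharipande \cite{HMP} proved that the
following number is finite.

\begin{notation}
We denote by $n_0(d,k)$ the least integer such that $F_k(X)$ has the expected
dimension for every $n\ge n_0(d,k)$ and every smooth hypersurface \eqref{X}. We
put
\[
e_i=\binom{d+i-2}{i-1}=\dim\Sym^{d-1}\C^i,\qquad\text{so that}\qquad
e_1+\dots+e_{k+1}=\binom{d+k}{k}.
\]
\end{notation}

The best estimates known to us are those of Beheshti and Riedl \cite{BR}. They
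prove that $n_0(d,k)\le 2e_{k+1}+k-2$, with irreducibility for
$n\ge2e_{k+1}+k$, and they give a lower bound close to
$\frac2{k+1}\binom{d+k}{k}$. For fixed $k$ and large $d$ these two bounds differ
by a factor $k+1$. Mishra \cite{Mishra} has a result which also holds in positive
characteristic, in a more restricted range.

We address two problems.

I) For $d>n-2k+1$, find the largest dimension of $F_k(X)$ and a hypersurface
attaining it.

II) For each $k$, find the asymptotic value of $n_0(d,k)$ as $d\to\infty$.

The answers are given in Theorems \ref{th:large} and \ref{th:small}. According to
Theorem \ref{th:large}, the largest dimension in Problem I is $(k+1)(m-k)$ for
$n=2m+1$ and $(k+1)(m-k-1)+1$ for $n=2m$. This is the Beheshti--Starr conjecture.
The extra $1$ for even $n$ occurs because the largest linear spaces can then move
in a one-parameter family. According to Theorem \ref{th:small}, for $d\ge3$ and
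$k\ge2$ we have
\begin{equation}\label{n0}
\binom{d+k-1}{k}\ \le\ n_0(d,k)\ \le\
\Big(1+\frac{k}{d+k-1}\Big)\binom{d+k-1}{k}-1 .
\end{equation}
Hence $n_0(d,k)\sim d^k/k!$ for fixed $k$. We do not determine the exact value of
$n_0(d,k)$.

Part of our argument resembles the way Schlomiuk and Vulpe \cite{SV} detect the invariant
lines of a quadratic vector field. They move the origin to a variable point and
split the equations into homogeneous comitants, whose common zeros are the
invariant directions. After elimination, each line obtained by perturbing the
system contributes to a common factor of the resulting polynomials. The number of
lines is then controlled by the degree of a greatest common divisor.

Similar objects appear for linear spaces on $X$. Expanding $f$ along a variable
subspace gives comitants $f_\alpha$, whose common zeros are the linear spaces of
the next dimension. First order perturbations of a $k$-plane give a system of
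minors, and the perturbations which fix a point contribute to their common factor
(Lemma \ref{lm:gcd}). This bounds from above the degree which is left after the
factor is removed.

The lower bound for that degree has no counterpart in \cite{SV}. It is a division
lemma in the spirit of de Rham and Saito \cite{Saito}, proved in Section
\ref{s:div}. Cones of lines through a general point were used for the case $k=1$
in \cite{B06,LT}; for their combination with exterior powers and vanishing of
cohomology see \cite{B06,BM}. The comitants $f_\alpha$ appear in \cite{BR}, and
our Lemma \ref{lm:deg} is a variant of \cite[Lemma 2.1]{BR}. Our main inequality
is Theorem \ref{th:main}. Its first case, $i=2$, is Yu's theorem; the cases
$i\ge3$ are, as far as we know, new. The proof given here covers all $i$ at once.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Differentials of forms and Gauss maps along cones}\label{s:div}

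We agree that $\dim\emptyset=-1$. On a variety mapping to $\PP^n$ we write
$\OO(t)$ for the pull-back of $\OO_{\PP^n}(t)$. We need a special case of the
Kawamata--Viehweg vanishing theorem.

\begin{theorem}[{\cite[Theorem 4.3.1]{Laz}}]\label{th:KV}
Let $T$ be a smooth irreducible projective variety with a morphism to $\PP^n$
which is generically finite onto its image. Then $H^j(T,\OO(-t))=0$ for all $t>0$
and $j<\dim T$.
\end{theorem}

\begin{notation}\label{not:g}
In this section $g_1,\dots,g_r$ $(r\ge1)$ are forms on $V$ of positive degrees
$d_1,\dots,d_r$. We regard $dg_\nu$ as a section of $V^*\otimes\OO(d_\nu-1)$. We
denote by $\Sigma\subset\PP^n$ the locus where $dg_1,\dots,dg_r$ are linearly
dependent, and we put $s=\sum_\nu(d_\nu-1)$.
\end{notation}

\begin{lemma}\label{lm:div}
Let $P$ be a smooth irreducible projective variety and let $\varphi:P\to\PP^n$ be
a morphism which is generically finite onto its image. Assume that
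\[
r\le c\le\dim P,\qquad \dim\big(\varphi(P)\cap\Sigma\big)\le r-2 .
\]
If there is a nonzero $\Omega\in H^0(P,\Lambda^cV^*\otimes\OO(b))$ with
$dg_\nu\wedge\Omega=0$ for all $\nu$, then $b\ge s$.
\end{lemma}

\begin{proof}
A general linear subspace of codimension $r-1$ meets $\varphi(P)$ and misses
$\varphi(P)\cap\Sigma$. Let $T$ be a component of its preimage. By Bertini's
theorem $T$ is smooth of dimension $\dim P-r+1$, and it meets the dense open set
where $\varphi$ is quasi-finite and $\Omega\ne0$. So Theorem \ref{th:KV} applies
to $T$, and $\Omega|_T\neq0$. Put $q=c-r$. Then $0\le q<\dim T$.

The differentials $dg_\nu$ are independent at every point of $T$. They give an
exact sequence of vector bundles
\[
0\to E\to V^*\otimes\OO_T\to R\to0,\qquad E=\bigoplus_\nu\OO(1-d_\nu).
\]
The elements of $\Lambda^cV^*\otimes\OO_T$ whose exterior product with $E$ is
zero form the subbundle $\det E\otimes\Lambda^qR$. Hence $\Omega|_T$ is a nonzero
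section of $\Lambda^qR\otimes\OO(b-s)$. Consider the Koszul resolution
\[
0\to\Sym^qE\to\Sym^{q-1}E\otimes V^*\to\dots\to\Lambda^qV^*\otimes\OO_T
\to\Lambda^qR\to0 .
\]
Suppose that $b<s$. Then for $0\le j\le q$ the bundle
$\Sym^jE\otimes\Lambda^{q-j}V^*\otimes\OO(b-s)$ is a direct sum of line bundles
$\OO(-t)$ with $t>0$. Its $j$-th cohomology vanishes, because $j<\dim T$.
Breaking the resolution into short exact sequences we get
$H^0(T,\Lambda^qR\otimes\OO(b-s))=0$, a contradiction.
\end{proof}

Let $Y\subset\PP^n$ be an irreducible variety of codimension $c$, with affine
cone $\widehat Y$. Its \emph{Gauss map} $\gamma$ sends a smooth point $[y]$ to
the Pl\"ucker point of $T_y\widehat Y$ in
$\PP(\Lambda^{n+1-c}V)=\PP(\Lambda^cV^*)$. In the second space this is the
Pl\"ucker point of the annihilator of $T_y\widehat Y$.

\begin{definition}
Let $\ell\subset Y$ be a line which meets the smooth locus. Write the coordinates
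of $\gamma|_\ell$ as binary forms of one degree and divide them by their greatest
common divisor. The degree of the quotients is the \emph{Gauss degree} of $Y$
along $\ell$.
\end{definition}

\begin{proposition}\label{pr:cone}
Suppose that $g_1,\dots,g_r$ vanish on $Y$ and that $\dim(Y\cap\Sigma)\le r-2$.
Let $p$ be a smooth point of $Y$. Let $C\subset Y$ be an irreducible closed
subvariety which is a union of lines through $p$, and assume that
$r\le c\le\dim C$. Then the Gauss degree $b$ of $Y$ along a general line of $C$
through $p$ satisfies $b\ge s$.
\end{proposition}

\begin{proof}
Let $W$ be a resolution of the variety of lines of $C$ through $p$, and let
$\pi:P\to W$ be the corresponding $\PP^1$-bundle. The evaluation map
$\varphi:P\to C$ is birational and sends a section $\sigma$ of $\pi$ to $p$.

Since $P$ is smooth, the rational map $\gamma\circ\varphi$ is given by a section
$\Omega$ of $\Lambda^cV^*\otimes L$, where $L$ is a line bundle and the zeros of
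$\Omega$ have codimension at least two. A general fibre of $\pi$ misses these
zeros, so $L$ has degree $b$ on the fibres. Thus $L=\OO(b)\otimes\pi^*L_0$ for a
line bundle $L_0$ on $W$.

Because $p$ is a smooth point of $Y$, the map $\gamma\circ\varphi$ is regular near
$\sigma$ and constant on $\sigma$. Hence $L|_\sigma$ is trivial. So is
$\OO(b)|_\sigma$, and therefore $L=\OO(b)$. Finally, $dg_\nu$ annihilates the
tangent spaces of $\widehat Y$, whence $dg_\nu\wedge\Omega=0$. Lemma \ref{lm:div}
gives $b\ge s$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Integers associated to a family of linear spaces}\label{s:char}

From now on $k\ge1$, and $\FF\subset F_k(X)$ is a reduced and irreducible closed
subvariety. We view its points as subspaces $U\subset V$ of dimension $k+1$.

\begin{notation}
For $0\le i\le k+1$ we put
\[
I_i=\{(U,x_1,\dots,x_i)\mid U\in\FF,\ x_1,\dots,x_i\in U\}.
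\]
We denote by $B_i\subset V^i$ the closure of the image of $I_i$; thus $B_0$ is a
point. For $i\ge1$ the fibres of $B_i\to B_{i-1}$ are denoted by
\[
B_i(x_1,\dots,x_{i-1})=\{x\in V\mid(x_1,\dots,x_{i-1},x)\in B_i\}.
\]
\end{notation}

The variety $B_i$ is irreducible and stable under the natural action of $GL_i$ on
$V^i$. Omitting any one of the vectors maps $B_i$ dominantly to $B_{i-1}$. The
form $f$ vanishes on the span of every tuple in $B_i$.

\begin{definition}\label{df:c}
The \emph{codimensions} of $\FF$ are the integers
\[
c_i=n+1-(\dim B_i-\dim B_{i-1}),\qquad i=1,\dots,k+1 .
\]
\end{definition}

Thus $c_1$ is the codimension in $\PP^n$ of the variety swept out by $\FF$. The
members of $\FF$ through a general point of that variety sweep out a locus of
codimension $c_2$, and so on. The map $I_{k+1}\to B_{k+1}$ is birational, so
$\dim B_{k+1}=\dim\FF+(k+1)^2$. It follows that
\begin{equation}\label{dimF}
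\dim\FF=(k+1)(n-k)-(c_1+\dots+c_{k+1}).
\end{equation}

\begin{definition}
A point $(U,x_1,\dots,x_i)\in I_i$ is \emph{regular} if

(i) $U$ is a smooth point of $\FF$ and $x_1,\dots,x_i$ are linearly independent;

(ii) for each $j\le i$, the variety $B_j$ is smooth at $(x_1,\dots,x_j)$ and the
map $I_j\to B_j$ is a submersion at $(U,x_1,\dots,x_j)$.
\end{definition}

By generic smoothness the regular points form a dense open subset of $I_i$.

\begin{notation}
At a regular point we denote by $\TT_0\subset\Hom(U,V/U)$ the tangent space of
$\FF$ at $U$. For $j\le i$ and $x\in U$ we put
\[
\TT_j=\{\tau\in\TT_0\mid\tau(x_1)=\dots=\tau(x_j)=0\},\qquad
\TT_j(x)=\{\tau(x)\mid\tau\in\TT_j\}\subset V/U .
\]
\end{notation}

\begin{lemma}\label{lm:tan}
(a) If $(U,x_1,\dots,x_i)$ is regular, then $B_i(x_1,\dots,x_{i-1})$ is smooth of
dimension $n+1-c_i$ at $x_i$. Its tangent space there is the preimage of
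$\TT_{i-1}(x_i)$ in $V$. In particular $\dim\TT_{i-1}(x_i)=n-k-c_i$.

(b) We have $1\le c_1\le c_2\le\dots\le c_{k+1}\le n-k$.
\end{lemma}

\begin{proof}
(a) The map $I_i\to B_i$ is a submersion at the given point. So the tangent space
of $B_i$ consists of the tuples $(v_1,\dots,v_i)$ for which there is
$\tau\in\TT_0$ with $v_\nu\equiv\tau(x_\nu)$ modulo $U$ for all $\nu$. The same
description holds for $B_{i-1}$. Hence $B_i\to B_{i-1}$ is a submersion, and the
kernel of its differential is as stated.

(b) We have $c_1\ge1$ because $f$ vanishes on $B_1$, and $c_{k+1}\le n-k$ by (a).
For $i\ge2$ choose a regular point of $I_i$ which stays regular when $x_{i-1}$ is
omitted. Then (a) and the inclusion $\TT_{i-1}(x_i)\subset\TT_{i-2}(x_i)$ give
$c_{i-1}\le c_i$.
\end{proof}

\begin{remark}
The numbers $n-k-c_i$ are the characters of the tableau $\TT_0$ in the sense of
\'E.~Cartan (see \cite{EDS}).
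\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The comitants of a linear space and the main inequality}\label{s:com}

\begin{notation}\label{not:com}
Given $x_1,\dots,x_j\in V$, we define the \emph{comitants} $f_\alpha$ by the
expansion
\begin{equation}\label{exp}
f(x+t_1x_1+\dots+t_jx_j)=\sum_{|\alpha|\le d}t^\alpha f_\alpha(x).
\end{equation}
Thus $f_\alpha$ is a form of degree $d-|\alpha|$ in $x$, and $f_0=f$.
\end{notation}

Suppose that $f$ vanishes on $\langle x_1,\dots,x_j\rangle$. Then $f_\alpha=0$ for
$|\alpha|=d$. Moreover $f$ vanishes on $\langle x_1,\dots,x_j,x\rangle$ if and
only if $x$ is a common zero of the $f_\alpha$ with $|\alpha|<d$. Counting
monomials we find
\begin{equation}\label{count}
\#\{\alpha\mid|\alpha|<d\}=e_{j+1},\qquad
\sum_{|\alpha|<d}(d-|\alpha|)=e_{j+2}.
\end{equation}

The variety defined by the comitants may be singular although $X$ is smooth. The
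next lemma limits the part of its singular locus which we shall meet.

\begin{lemma}\label{lm:deg}
Let $0\le j\le k$ and let $(x_1,\dots,x_j)$ be a general point of $B_j$. The
vectors $x\in B_{j+1}(x_1,\dots,x_j)$ for which the covectors $df_\alpha(x)$,
$|\alpha|<d$, are linearly dependent form an affine cone of dimension at most
$e_{j+1}-1$.
\end{lemma}

\begin{proof}
To a tuple $z=(x_1,\dots,x_j,x)\in V^{j+1}$ we associate the linear map
\[
\Theta_z:\Sym^{d-1}\C^{j+1}\to V^*,\qquad
\lambda\mapsto\lambda(\partial_{x_1},\dots,\partial_{x_j},\partial_x)f .
\]
Here $\partial_v$ is the derivative along the constant vector $v$, so that the
right-hand side is a linear form. The monomials are sent to nonzero multiples of
the covectors $df_\alpha(x)$, $|\alpha|<d$. The $(d-1)$-th power of the last
variable corresponds to $\alpha=0$.

Let $D\subset V^{j+1}$ be the closed set where $\Theta_z$ is not injective. Let
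$D^\circ\subset D$ be the constructible set where $df(x)$ is a linear combination
of the $df_\alpha(x)$ with $\alpha\ne0$. The set $D$ is stable under $GL_{j+1}$.
After a general linear substitution, any nonzero form of degree $d-1$ contains the
$(d-1)$-th power of the last variable. Therefore $D^\circ$ meets every orbit in
$D$ in a dense subset.

We first bound the fibre of $D^\circ$ over an arbitrary $(x_1,\dots,x_j)$. It is
the projection to $V$ of
\[
\Big\{(\lambda,x)\in\C^{\,e_{j+1}-1}\times V\ \Big|\
df(x)+\sum_{0<|\alpha|<d}\lambda_\alpha\,df_\alpha(x)=0\Big\}.
\]
For fixed $\lambda$ the leading forms of these $n+1$ equations are the partial
derivatives of $f$. As $X$ is smooth, the equations have no solutions at infinity,
and so they have only finitely many solutions. Thus the fibre of $D^\circ$ has
dimension at most $e_{j+1}-1$.

Now let $D'$ be an irreducible component of $D\cap B_{j+1}$. It is stable under
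the connected group $GL_{j+1}$. Hence $D'\cap D^\circ$ is dense in $D'$, and
$\dim D'\le\dim B_j+e_{j+1}-1$. The fibre of $D'$ over a general point of $B_j$ is
therefore empty or of dimension at most $e_{j+1}-1$.
\end{proof}

Next we construct the varieties to which Proposition \ref{pr:cone} will be
applied. Fix $i$ with $2\le i\le k+1$. Let $B_i^\circ$ be a dense open subset of
$B_i$ contained in the image of the regular points of $I_i$. Choose
$(x_1,\dots,x_i)\in B_i^\circ$ such that Lemma \ref{lm:deg} holds for
$(x_1,\dots,x_{i-2})$.

\begin{notation}\label{not:YC}
We denote by $\widehat Y$ the irreducible component of
$B_{i-1}(x_1,\dots,x_{i-2})$ through $x_{i-1}$, and by $\widehat C$ the
irreducible component of $B_i(x_1,\dots,x_{i-1})$ through $x_i$. They are unique
by Lemma \ref{lm:tan}(a), and they are affine cones. We denote their
projectivizations by $Y$ and $C$, and we put $p=[x_{i-1}]$.
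\end{notation}

\begin{lemma}\label{lm:YC}
The variety $Y$ has codimension $c_{i-1}$ and is smooth at $p$. The variety $C$
has dimension $n-c_i$, is a union of lines through $p$, and is contained in $Y$.
\end{lemma}

\begin{proof}
The dimensions and the smoothness are given by Lemma \ref{lm:tan}(a). The maps
$x\mapsto tx+t'x_{i-1}$ with $t\ne0$ form a connected group which preserves
$B_i(x_1,\dots,x_{i-1})$. So this group preserves $\widehat C$, and $C$ is a union
of lines through $p$.

Omitting $x_{i-1}$ shows that $\widehat C\subset B_{i-1}(x_1,\dots,x_{i-2})$.
Since $\widehat C$ is irreducible and contains $x_{i-1}$, it lies in
$\widehat Y$.
\end{proof}

\begin{lemma}\label{lm:gcd}
The Gauss degree of $Y$ along a general line of $C$ through $p$ is at most
$c_i-c_{i-1}$.
\end{lemma}

\begin{proof}
For a general $x\in\widehat C$ the tuple $(x_1,\dots,x_{i-1},x)$ lies in
$B_i^\circ$. So there is $U$ such that $(U,x_1,\dots,x_{i-1},x)$ is regular. We
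parametrize the line by $y=t_0x_{i-1}+t_1x$, and we put
\[
a=n-k-c_{i-1},\qquad a'=n-k-c_i .
\]
The point $(U,x_1,\dots,x_{i-2},y)$ is regular for $y=x_{i-1}$, hence also for
general $(t_0,t_1)$. By Lemma \ref{lm:tan}(a), the space $T_y\widehat Y$ is then
the preimage of $\TT_{i-2}(y)$, and $\dim\TT_{i-2}(y)=a$.

By the same lemma there are $\tau_1,\dots,\tau_{a'}\in\TT_{i-1}$ whose values at
$x$ are independent. They vanish at $x_{i-1}$, so
\begin{equation}\label{factor}
\tau_\nu(y)=t_1\,\tau_\nu(x),\qquad \nu=1,\dots,a'.
\end{equation}
Complete them by $\tau_{a'+1},\dots,\tau_a\in\TT_{i-2}$ so that
$\tau_1(y),\dots,\tau_a(y)$ is a basis of $\TT_{i-2}(y)$ for general $(t_0,t_1)$.
If $u_0,\dots,u_k$ is a basis of $U$, then the Gauss map along the line is given
by
\[
u_0\wedge\dots\wedge u_k\wedge\tau_1(y)\wedge\dots\wedge\tau_a(y).
\]
The coordinates of this vector are minors which are binary forms of degree $a$.
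By \eqref{factor} they have the common factor $t_1^{a'}$. So the Gauss degree is
at most $a-a'=c_i-c_{i-1}$.
\end{proof}

\begin{theorem}\label{th:main}
Let $X$ be a smooth hypersurface \eqref{X} and let $\FF\subset F_k(X)$ be an
irreducible closed subvariety with codimensions $c_1,\dots,c_{k+1}$. If
$2\le i\le k+1$ and $c_{i-1}+c_i\le n$, then
\[
c_i-e_i\ \ge\ c_{i-1}-e_{i-1}\ \ge\ \dots\ \ge\ c_1-e_1\ \ge\ 0 .
\]
\end{theorem}

\begin{proof}
We use induction on $i$. We have $c_1\ge1=e_1$. By Lemma \ref{lm:tan}(b) the
hypothesis for $i$ implies the hypothesis for all smaller indices. So only the
first inequality has to be proved, and we may use that $c_{i-1}\ge e_{i-1}$.

Take $Y$, $C$ and $p$ from Notation \ref{not:YC}. As $g_1,\dots,g_r$ take the
comitants $f_\alpha$, $|\alpha|<d$, of the tuple $(x_1,\dots,x_{i-2})$. They
vanish on $Y$. By \eqref{count} the numbers of Notation \ref{not:g} are
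\[
r=e_{i-1},\qquad s=e_i-e_{i-1}.
\]
Lemma \ref{lm:deg} gives $\dim(Y\cap\Sigma)\le r-2$. Moreover
$r\le c_{i-1}\le n-c_i=\dim C$. In view of Lemma \ref{lm:YC}, all hypotheses of
Proposition \ref{pr:cone} hold. That proposition and Lemma \ref{lm:gcd} give
\[
e_i-e_{i-1}\ \le\ b\ \le\ c_i-c_{i-1}. \qedhere
\]
\end{proof}

\begin{remark}
For $k=1$ the theorem says that $c_1+c_2\ge n+1$ or $c_2\ge c_1+d-1$. With
\eqref{dimF} and $y=n-c_1$ this is Yu's inequality
$\dim\FF\le\max\{n-3,\,2y-d-1\}$. The hypothesis $c_{i-1}+c_i\le n$ cannot be
weakened: for the $k$-planes of a linear space $\PP^m\subset X\subset\PP^{2m+1}$
all $c_i$ equal $m+1$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The families of linear spaces on hypersurfaces with $d>n-2k+1$}

In this section $1\le k<n/2$ and $m=\lfloor n/2\rfloor$. We begin with a bound
which uses only the first order deformations of one plane, in the spirit of
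\cite{B05,Starr}.

\begin{lemma}\label{lm:c1}
If $d>n-2k+1$, then $c_1\ge k+1$ for every $\FF$.
\end{lemma}

\begin{proof}
Suppose that $c_1\le k$, and let $(U,x_1)\in I_1$ be regular. Then
$\dim\TT_0(x_1)=n-k-c_1\ge n-2k$. Choose $\tau_1,\dots,\tau_{n-2k}\in\TT_0$ with
independent values at $x_1$, and a basis $u_0,\dots,u_k$ of $U$. For $x\in U$ put
\[
\Omega(x)=u_0\wedge\dots\wedge u_k\wedge\tau_1(x)\wedge\dots\wedge\tau_{n-2k}(x)
\in\Lambda^{n+1-k}V\cong\Lambda^kV^* .
\]
This is a nonzero section of $\Lambda^kV^*\otimes\OO(n-2k)$ on $\PP(U)=\PP^k$.
Since $\FF\subset F_k(X)$, the covector $df(x)$ annihilates $U$ and all
$\tau_\nu(x)$. Hence $df\wedge\Omega=0$.

We apply Lemma \ref{lm:div} with $P=\PP(U)$, $r=1$, $g_1=f$ and $c=k$; here
$\Sigma$ is empty. It gives $n-2k\ge d-1$, contrary to the hypothesis.
\end{proof}

\begin{theorem}\label{th:large}
Let $1\le k<n/2$ and let $X\subset\PP^n$ be a smooth hypersurface of degree $d$.

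(i) If $d>n-2k+1$, then $\dim F_k(X)$ is at most the number in the middle column
of Table~1. The same holds if $kd\ge n+(k-1)(m+1)$.

(ii) In both ranges the bound is attained by the Fermat hypersurface, with the
family indicated in the last column.
\end{theorem}

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|l|}
\multicolumn{3}{r}{\bf Table 1}\\
\hline
$n$ & Largest dimension of $F_k(X)$ & Extremal family\\
\hline\hline
$2m+1$ & $(k+1)(m-k)$ & $k$-planes in one $\PP^m$\\
\hline
$2m$ & $(k+1)(m-k-1)+1$ & $k$-planes in a one-parameter family of $\PP^{m-1}$\\
\hline
\end{tabular}
\end{center}

\noindent\emph{Proof of Theorem \ref{th:large}.}
Let $\FF$ be an irreducible component of $F_k(X)$ with its reduced structure. By
\eqref{dimF}, for either parity of $n$ the bound of Table 1 for $\dim\FF$ is
equivalent to
\begin{equation}\label{goal}
c_1+\dots+c_{k+1}\ \ge\ n+1+(k-1)(m+1).
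\end{equation}
We distinguish two cases and then give the examples.

\subsection{The case $c_1+c_2\ge n+1$}

Since $c_1\le c_2$, we have $c_2\ge\lceil(n+1)/2\rceil=m+1$. Hence each of the
$k-1$ numbers $c_3,\dots,c_{k+1}$ is at least $m+1$, and \eqref{goal} follows.

\subsection{The case $c_1+c_2\le n$}

Theorem \ref{th:main} gives $c_2\ge c_1+d-1$. If $d>n-2k+1$, then Lemma
\ref{lm:c1} yields
\[
c_2\ \ge\ (k+1)+(n-2k+1)\ >\ n-k .
\]
This contradicts Lemma \ref{lm:tan}(b), so the case does not occur in the first
range. In the second range we use that $c_i\ge c_2\ge d$ for $i\ge2$. The
left-hand side of \eqref{goal} is then at least $1+kd$, and \eqref{goal} follows.
This proves (i).

\subsection{The Fermat hypersurface}

Let $f=z_0^d+\dots+z_n^d$ and $\zeta^d=-1$. For $n=2m+1$ the equations
$z_{2\nu}=\zeta z_{2\nu+1}$, $0\le\nu\le m$, define a $\PP^m$ in $X$. Its
$k$-planes form a family of dimension $(k+1)(m-k)$.

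For $n=2m$ we impose these equations for $0\le\nu\le m-2$. We also require
$(z_{n-2},z_{n-1},z_n)$ to be proportional to a given point of the plane Fermat
curve. This gives a one-parameter family of spaces $\PP^{m-1}\subset X$, any two
of which meet in the same $\PP^{m-2}$. A general $k$-plane of one of them lies in
no other. So we obtain a family of dimension $(k+1)(m-k-1)+1$. This proves (ii).
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The families of linear spaces on hypersurfaces with $n\ge e_k+e_{k+1}-1$}

In this section $d\ge3$ and $k\ge2$. Then the $e_i$ increase, and
\begin{equation}\label{ek}
e_k\ge\binom{k+1}{2}\ge k+1,\qquad e_{k+1}-e_k=\binom{d+k-2}{k}\ge k+1 .
\end{equation}

\begin{notation}
For a family $\FF$ we put $\Delta_0=0$ and
$\Delta_i=\sum_{\nu\le i}(c_\nu-e_\nu)$ for $1\le i\le k+1$. By \eqref{dimF},
$\dim\FF$ is the expected dimension minus $\Delta_{k+1}$.
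\end{notation}

\begin{lemma}\label{lm:Delta}
(a) If $n\ge e_k+e_{k+1}-1$, then $\Delta_i\ge0$ for all $i$.

(b) If $n\ge e_k+e_{k+1}$ and $\Delta_{k+1}=0$, then $c_i=e_i$ for all $i$.
\end{lemma}

\begin{proof}
We have $\Delta_0=0$ and $\Delta_1\ge0$. Let $i\ge2$. If $c_{i-1}+c_i\le n$, then
$\Delta_i\ge\Delta_{i-1}$ by Theorem \ref{th:main}. Otherwise
\begin{equation}\label{step}
\Delta_i\ \ge\ \Delta_{i-2}+(n+1-e_{i-1}-e_i)\ \ge\ \Delta_{i-2}.
\end{equation}
This proves (a) by induction.

In the situation of (b), the first inequality of \eqref{step} for $i=k+1$ would
give $\Delta_{k+1}\ge1$. Hence $c_k+c_{k+1}\le n$, and Theorem \ref{th:main} gives
$c_i\ge e_i$ for all $i$. As $\Delta_{k+1}=0$, all these are equalities.
\end{proof}

\begin{theorem}\label{th:small}
Let $d\ge3$ and $k\ge2$.

(i) If $n\ge\binom{d+k-1}{k}+\binom{d+k-2}{k-1}-1$, then for every smooth
hypersurface $X\subset\PP^n$ of degree $d$ the scheme $F_k(X)$ is a nonempty local
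complete intersection of the expected dimension.

(ii) If the inequality in (i) is strict, then $F_k(X)$ is moreover irreducible and
reduced.

(iii) For $n=\binom{d+k-1}{k}-1$ there is a smooth hypersurface $X\subset\PP^n$ of
degree $d$ such that $F_k(X)$ is nonempty and has dimension larger than expected.

In particular \eqref{n0} holds.
\end{theorem}

Table 2 compares these bounds for $n_0(d,k)$ with the earlier upper bound.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|c|c|}
\multicolumn{7}{r}{\bf Table 2}\\
\hline
$(d,k)$ & $(3,2)$ & $(5,2)$ & $(10,2)$ & $(5,3)$ & $(10,3)$
 & $k$ fixed, $d\to\infty$\\
\hline\hline
Lower bound from (iii) & 6 & 15 & 55 & 35 & 220 & $\sim d^k/k!$\\
\hline
Upper bound from (i) & 8 & 19 & 64 & 49 & 274 & $\sim d^k/k!$\\
\hline
Upper bound from \cite{BR} & 12 & 30 & 110 & 71 & 441 & $\sim2d^k/k!$\\
\hline
\end{tabular}
\end{center}

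\noindent\emph{Proof of Theorem \ref{th:small}.}
We treat the three assertions in turn.

\subsection{The case $n\ge e_k+e_{k+1}-1$}

By \eqref{ek} we have $n-k\ge e_{k+1}$, so $(k+1)(n-k)\ge e_1+\dots+e_{k+1}$.
Hence $F_k(X)$ is nonempty by Proposition \ref{pr:DM}. By Lemma \ref{lm:Delta}(a)
no component has dimension larger than expected. Since $F_k(X)$ is locally defined
by $\binom{d+k}{k}$ equations in the Grassmannian, (i) follows.

\subsection{The case $n\ge e_k+e_{k+1}$}

By (i) and Lemma \ref{lm:Delta}(b), every component $\FF$ of $F_k(X)$ has
$c_i=e_i$ for all $i$.

Let $x_1,\dots,x_j$ be independent vectors such that $f$ vanishes on their span
$\Lambda$. By \eqref{exp}, the ideal generated by their comitants is invariant
under translations by $\Lambda$. It therefore defines a subscheme
\[
Z(x_1,\dots,x_j)\subset\PP(V/\Lambda)=\PP^{n-j}.
\]
This subscheme is cut out by the restrictions of the $e_{j+1}$ comitants to any
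complement of $\Lambda$. We prove the following two statements together, by
induction on $j$.

\smallskip
$(A_j)$, $0\le j\le k+1$: the variety $B_j$ is the same for all components $\FF$.

$(S_j)$, $0\le j\le k$: for a general point of $B_j$ the scheme $Z(x_1,\dots,x_j)$
is smooth and irreducible of codimension $e_{j+1}$.
\smallskip

For $j=0$ both are clear, as $Z=X$. Assume $(A_j)$ and $(S_j)$, where $j\le k$. A
general fibre $B_{j+1}(x_1,\dots,x_j)$ has codimension $c_{j+1}=e_{j+1}$ in $V$.
It lies in the common zero set of the comitants, which by $(S_j)$ is irreducible
of the same codimension. So the two sets coincide. The irreducible variety
$B_{j+1}$ is determined by its general fibres over $B_j$, and $(A_{j+1})$ follows.

Now let $j<k$, and put $Z=Z(x_1,\dots,x_j)$ for a general point of $B_j$. Let
$x_{j+1}$ represent a general point $z$ of $Z$. The comitants of
$(x_1,\dots,x_{j+1})$ are obtained by expanding those of $(x_1,\dots,x_j)$ along
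$x_{j+1}$. Hence $Z(x_1,\dots,x_{j+1})$ is the scheme of lines of $Z$ through $z$.

In characteristic zero every line $\ell$ through a general point of a smooth
projective variety has globally generated normal bundle \cite[II.3.11]{Kol}. The
scheme of these lines is therefore smooth of dimension $-K_Z\cdot\ell-2$. By
adjunction and \eqref{count} this number is $n-j-1-e_{j+2}$. It is at least
$e_k-k$, which is positive by \eqref{ek}. So $Z(x_1,\dots,x_{j+1})$ is a smooth
complete intersection of positive dimension and of codimension $e_{j+2}$, and
hence it is irreducible. Being smooth of this dimension is a constructible
condition on the point of $B_{j+1}$, and we have checked it on a dense subset.
This proves $(S_{j+1})$.

Since $B_{k+1}$ determines $\FF$, the statement $(A_{k+1})$ shows that $F_k(X)$ is
irreducible.

It remains to see that $F_k(X)$ is reduced. Let $U$ be spanned by a general point
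$(x_1,\dots,x_{k+1})$ of $B_{k+1}$. By $(S_k)$, the differentials of the comitants
of $(x_1,\dots,x_k)$ are independent at $x_{k+1}$. These differentials are the
coefficients of the polynomial map $df:U\to V^*$. Therefore the map
$V/U\to\Sym^{d-1}U^*$, $v\mapsto(\partial_vf)|_U$, is surjective. Then so is
\[
\Hom(U,V/U)\to\Sym^dU^*,\qquad \tau\mapsto\big(x\mapsto df(x)(\tau(x))\big),
\]
which is the differential of the equations of $F_k(X)$ at $U$. Thus $F_k(X)$ is
generically smooth. Being a local complete intersection, it is reduced. This
proves (ii).

\subsection{The case $n=e_{k+1}-1$}

We use a conical hyperplane section, as in the standard example for lines
\cite[\S3.1]{BR}. Let $f=z_0^d-z_1^d+g(z_2,\dots,z_n)$, where $g$ defines a smooth
hypersurface $X'\subset\PP^{n-2}$. Then $X$ is smooth, and its section by
$z_0=z_1$ is a cone over $X'$. Joining with the vertex gives an injective map
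$F_{k-1}(X')\to F_k(X)$.

The expected dimension of $F_{k-1}(X')$ is
\[
\delta=k(n-1-k)-(e_1+\dots+e_k).
\]
By \eqref{ek} we have $n-1-k\ge e_k-1$, and so $\delta\ge e_k-e_1-k\ge0$. By
Proposition \ref{pr:DM}, $F_{k-1}(X')$ is nonempty, and its dimension is at least
$\delta$. Finally
\[
\delta-\Big[(k+1)(n-k)-\binom{d+k}{k}\Big]=e_{k+1}-n=1 ,
\]
which proves (iii). The estimate \eqref{n0} follows from (i), (iii) and the
identity $e_k=\frac{k}{d+k-1}\,e_{k+1}$.
\qed

\begin{remark}
The ratio of the two bounds in \eqref{n0} tends to $1$ whenever $k/d\to0$. For
fixed $d$ and large $k$ it is still close to $2$. The term $e_k$ in the upper
bound comes from the locus in Lemma \ref{lm:deg}. We do not know whether
$n_0(d,k)=\binom{d+k-1}{k}$ for all $d\ge3$.
\end{remark}

\end{document}
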